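\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\CC}{{\cal C}}
\newcommand{\II}{{\cal I}}
\newcommand{\KK}{{\cal K}}
\newcommand{\NN}{{\cal N}}
\newcommand{\PP}{{\cal P}}
\newcommand{\cc}{{\bf c}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\lk}{{\rm lk}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\proof}{\noindent\textbf{Proof\ }}
\newcommand{\proofof}[1]{\noindent\textbf{Proof of #1\ }}
\newcommand{\qed}{\ \mbox{qed.}}
\begin{document}

\title{Casson invariants of arbitrary rank and finite type invariants of integral homology 3-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
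\maketitle

\begin{abstract}
\noindent Rozansky and Witten predicted that the Casson invariant of a compact Lie group is of finite type. With the counter-terms normalized by the Chern-Simons invariant, we show that this fails for every simple group of rank at least two. The cause is a spectral flow obstruction along the reducible strata. We prove, in all ranks, that a linear combination of Casson invariants in which the obstructions cancel is of finite type. Such combinations form a polynomial algebra on seven generators, of ranks 1, 2, 2, 3, 4, 4 and 6.
\end{abstract}

\section{Introduction}

Casson's invariant \cite{AM} of an oriented integral homology 3-sphere (ZHS) counts representations of the fundamental group into $SU(2)$. It is also the first non-trivial invariant of finite type in the sense of Ohtsuki \cite{Oh1}. In 1990 Cappell-Lee-Miller \cite{CLM1} announced Casson invariants for other compact groups. Boden-Herald \cite{BH} constructed one for $SU(3)$, and Bai-Zhang \cite{BZ} for all $SU(n)$. Bai \cite{Bai} expressed these in terms of Heegaard splittings.

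One would like the two descriptions of Casson's invariant to persist in higher rank. Rozansky-Witten \cite{RW} argued on physical grounds that the Casson invariant of a group of rank $r$ should be of finite type, of order $3r$. Lescop asked whether the $SU(n)$ invariants are of finite type \cite[\S10.1]{Oh2}. For $SU(3)$ the answer is no, both for the invariant of \cite{BH} and for its integer valued variant \cite{BHKK,BHK1,BHK2}. We know of no published result for the other simple groups, nor of any published positive result beyond rank one.

\subsection{The spectral flow obstruction}

When $G$ has rank at least two, irreducible representations are born from reducible ones as the perturbation varies. The count must therefore be corrected by counter-terms, made from the spectral flow (here, the Maslov index) normal to the reducible strata. This depends on a path. The ambiguity has one component for each simple factor of each maximal Levi subgroup, and we assemble these into an expression $o(G)$. Following Walker \cite{Wal} and Boden-Herald, one can remove the ambiguity by a symplectic area, that is by a Chern-Simons invariant. The result is a real number $\lambda_G(Y)$.

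Lim \cite{Lim} found a different remedy for $SU(3)$. He observed that the $U(2)$-Seiberg-Witten equations have the same reducible stratum and a proportional obstruction, so that a combination of the two counts needs no such correction. His purpose was to obtain an integer.

\subsection{Cancellation and finite type}

We apply Lim's idea to the problem of Rozansky-Witten and Lescop, playing different compact groups against one another. Our results may be summarized thus:

\textit{If $G$ is simple of rank at least two then $\lambda_G$ is not of finite type. If $\sum k_G\,o(G)=0$ then $\sum k_G\lambda_G$ is rational valued and of finite type.}

For instance
\begin{equation}\label{rank3}
8\lambda_{Sp(3)}-4\lambda_{Spin(7)}-17\lambda_{SU(4)}+32\lambda_{SU(2)}\lambda_{SU(3)}
\end{equation}
is of finite type, although none of the simple groups of rank two or three in it gives a finite type invariant. There are further combinations involving $Spin(8)$, $F_4$ and $E_6$.

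Here is the mechanism. Once the obstructions cancel, the count is unchanged by bordisms of the handlebody Lagrangian which need not be Lagrangian, provided they are made in all the groups at once. The homology of these bordisms can be analysed one stratum at a time, in the manner of Conner-Floyd \cite{CF}. As in Casson's own argument, the Torelli group acts trivially on the basic pieces. We find that in genus $g$ the count is a polynomial function on the Torelli group of degree $O(\sqrt g)$. But a product of $k$ suitable generators involves only $3k$ handles, so a bound which is less than linear in $g$ is in fact uniform.

We fall short of the full prediction in the following respects. Our bound on the order depends only on the rank, but it is not the predicted $3r$, and we do not compute the weight systems. Failure of finite type is proved for single simple groups with the counter-terms above, and not for every combination with non-zero obstruction. Finally, $\lambda_G$ is defined here from a Heegaard splitting; we neither use nor prove a comparison with the normalizations of \cite{BH,BZ}.

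In \S\ref{basics} we describe the representation spaces and their strata. \S\ref{definition} defines the invariant and states the theorems. \S\ref{proof-main} proves the main theorem and \S\ref{others} the remaining two. Signs are settled in \S\ref{orient}.

\section{Representation spaces}\label{basics}

\textbf{Standing Convention} \textit{$Y=Y_0\cup_\Sigma Y_1$ is a Heegaard splitting of a ZHS, of genus $g\ge3$. The groups $G$ are compact and simply connected. Homology has rational coefficients.}

\subsection{The Lagrangians}

Remove a disk from $\Sigma$. The representations of the remaining surface form $G^{2g}$, with boundary holonomy $\Phi\colon G^{2g}\to G$. Let $U\subset\mathfrak g$ consist of the elements on which all roots are less than a small $\delta$ in absolute value. Put $M=M_G=\Phi^{-1}(\exp U)$ and $\mu=\log\Phi$. We use the following facts.
\begin{enumerate}
\item[(a)] $M$ is symplectic with moment map $\mu$. Mapping classes fixing the disk act by equivariant symplectomorphisms preserving $\mu$. The sets $L_i=\Hom(\pi_1Y_i,G)\cong G^g$ are Lagrangian \cite{Je,AMM,Bai}.
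\item[(b)] For small $\delta$, $M$ retracts onto $\mu^{-1}(0)$ and is simply connected. The symplectic forms $\omega_H$ of the simple factors $H$ of $G$, normalized to be primitive integral classes, are a basis of $H^2(M)$ \cite{AB}.
\item[(c)] For $\eta\in U$ with centralizer $G_\eta$, the ring $H^*_{G_\eta}(\mu^{-1}(\eta))$ is generated by $H^*(BG_\eta)$ and the K\"unneth components of the characteristic classes of the universal bundle \cite{AB,BTW}. Thus the Torelli group acts trivially on it.
\end{enumerate}
Since $Y$ is a ZHS, the trivial representation $\theta$ is a transverse point of $L_0\cap L_1$, and the only abelian one.

\subsection{Reducibles}

Let $T$ be a maximal torus of $G/Z(G)$ and $W$ the Weyl group. We work $T$-equivariantly. Let $X\subset M$ be the zero set of the moment map of $T$.

A \textit{flat} $F$ is the set of all roots in a subspace spanned by roots. Its common kernel is a torus $S_F\subset T$, whose dimension is the \textit{corank} of $F$. Let $C_F\subset G$ be the centralizer of $S_F$ and $G_F$ its commutator subgroup, which is simply connected. The fixed set of $S_F$ is $Z_F=M\cap C_F^{2g}$. The identity component of the stabilizer of a point is always some $S_F$, and we then say that the point has \textit{type} $F$. Points whose type is the whole root system are \textit{regular}.

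The group $\Gamma_F=\Hom(\pi_1Y_0,Z(C_F))$ acts on $Z_F$ by multiplication. We write $\Gamma=\Hom(\pi_1Y_0,Z(G))$. As $Y$ is a ZHS,
\begin{equation}\label{levi}
L_0\cap Z_F=L_0(G_F)\cdot\Gamma_F,\qquad
L_1\cap(M_{G_F}\cdot\Gamma_F)=L_1(G_F).
\end{equation}

Under $C_F$ the Lie algebra $\mathfrak g$ is the sum of the centre of ${\rm Lie}\,C_F$, the simple ideals $\mathfrak h$, and spaces $\mathfrak g_\chi$. Here $\chi$ runs over the non-zero weights of $S_F$ \textit{up to sign}, and a choice of sign makes $\mathfrak g_\chi$ complex. Along $Z_F$ the bundle $TM=\mathfrak g^{2g}$ splits symplectically in the same way. We call the summands $N_\chi=\mathfrak g_\chi^{2g}$ and $N_H=(\mathfrak h\otimes\C)^{2g}$ the \textit{blocks}.

The symplectic form gives each block a Hermitian form of signature zero. Given a splitting $N_+\oplus N_-$ into definite parts, the maximal isotropic subspaces are the graphs of the unitary maps $N_+\to N_-$. In $N_\chi$ these are the $S_F$-invariant Lagrangians.

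Let $i_H(V)$ be the Dynkin index of a complex representation $V$ under the simple factor $H$ of $G_F$. Thus the standard representation of $SU(n)$ has index 1. We abbreviate $i_H(\mathfrak g_\chi)$ to $i_H(\chi)$.

\begin{lemma}\label{index}
On $M_{G_F}$ the block belonging to $V$ has
$$c_1(N_+)-c_1(N_-)=\pm2\sum_Hi_H(V)[\omega_H],$$
with a universal sign.
\end{lemma}

\proof By (b) it suffices to restrict to the abelian representations. There $V$ is a sum of lines, and each summand of the block is pulled back from $U(1)^{2g}$ by the corresponding weight. On $U(1)^{2g}$ the bundle $N_+-N_-$ is the index of the twisted signature operator of $\Sigma$, whose first Chern class is $\pm2$ times the intersection form. The sum of the squares of the weights is the Dynkin index times the basic inner product.\qed

\subsection{Perturbations}

Fix a finite set ${\cal S}$ of isomorphism types of groups, closed under $G\mapsto G_F$ and under taking simple factors. By an automorphism of $G$ we mean one preserving $T$.

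A \textit{perturbation} is a small isotopy of all the $L_0(G)$, $G\in{\cal S}$, through $T$-invariant Lagrangians in $X$. It must be stationary near $\theta$, and must preserve invariance under $\Gamma$ and under automorphisms, as well as the first relation of (\ref{levi}). It is \textit{non-degenerate} if the resulting $L_0'$ meet the $L_1$ cleanly in finitely many $T$-orbits.

\begin{lemma}
There are arbitrarily small non-degenerate perturbations.
\end{lemma}

\proof We use the flows of small functions $h_G$, invariant under $T$, automorphisms and $\Hom(\pi_1\Sigma,Z(G))$, and chosen by induction on the rank. For a product take the sum over the factors.

For simple $G$, prescribe $h_G$ on each $Z_F\ne M$ to be the pull-back of $\sum h_H$. Each $h_H$ is here multiplied by the index of $H$ in $G$, so that the flows agree. These prescriptions agree on overlaps. The $Z_F$ are locally coordinate subspaces, so the function extends to $M$, vanishing near the abelian locus.

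By induction the intersection is non-degenerate along $Z_F$, and also in $N_\chi$ unless $F$ and $\chi$ together span all the roots. In that case $F$ has corank one. We then add, near the finitely many orbits concerned, a generic small multiple of the squared distance to $Z_F$. The regular intersections are now a compact set. They are made non-degenerate by the density of equivariant Morse functions \cite{Was}.\qed

\section{Definition of the Invariant}\label{definition}

\subsection{Counter-terms}

Fix a small non-degenerate perturbation, and let $x\in L_0'\cap L_1$ have type $F$. Rotate $T_xL_0'$ slightly in the positive direction (\S\ref{orient}). Let $\epsilon(x)=\pm1$ be the sign of its intersection with $T_xL_1$, normalized by $\epsilon(\theta)=1$.

By (\ref{levi}), $x\in M_{G_F}$. Join $\theta$ to $x$ by paths in $L_0'(G_F)$ and in $L_1(G_F)$, and span the loop by a disk $D\subset M_{G_F}$. After trivializing $N_\chi$ over $D$, the two paths of tangent spaces have a Maslov index $n_\chi$, counted in complex dimensions.

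For a family of real numbers $t=(t_H)$, call the vector
$$i(t)=\Bigl(\sum\nolimits_Hi_H(\chi)\,t_H\Bigr)_\chi$$
a \textit{shift}. By Lemma~\ref{index}, another choice of $D$ changes $n=(n_\chi)$ by a shift.

Near $x$ there is a point of the unperturbed intersection $L_0(G_F)\cap L_1(G_F)$, and near $D$ a corresponding disk $\widehat D$. Put
\begin{equation}\label{area}
m(x)=n-i(a),\qquad a_H=\pm2\int_{\widehat D}\omega_H,
\end{equation}
with the sign that makes this independent of $D$. The nearby point does not matter either: the intersection is a real algebraic set, and the area is constant along paths in it.

The counter-term is given by the polynomial
\begin{equation}
P_F(m)=\sum_{B}\frac{1}{|\det B|}\prod_{\chi\in B}m_\chi .
\end{equation}
Here $B$ runs over the sets of weights which form a rational basis of the character lattice of $S_F$. At a regular point $P_F=1$. Define
\begin{equation}\label{lambda}
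\lambda_G(Y)=\frac1{|W|}\sum_{x\in(L_0'\cap L_1)/T}\frac{\epsilon(x)\,P_F(m(x))}{|\pi_0{\rm Stab}_T(x)|}.
\end{equation}

\begin{prop}\label{invariance}
$\lambda_G(Y)$ is an oriented diffeomorphism invariant of $Y$, and $\lambda_{G\times G'}=\lambda_G\lambda_{G'}$.
\end{prop}

This is proven in \S\ref{count}.

\begin{remark}\rm
Since $\chi(G/T)=|W|$, a non-degenerate conjugacy class of representations with finite centralizer $Z$ contributes $\pm1/|Z/Z(G)|$ to (\ref{lambda}). Thus $\lambda_G$ is the signed count of irreducible representations, with corrections from the reducibles. For $G=SU(2)$ it is twice Casson's invariant, up to sign.
\end{remark}

\subsection{The obstruction}

Let $\PP$ be the polynomial algebra over $\Q$ on the isomorphism types of simple groups, graded by rank. Its monomials are the groups $G$, and $\lambda$ extends linearly to $\cc\in\PP$.

If $F$ has corank one, its weights are multiples $j\chi_0$ of a primitive weight. For each simple factor $H$ of $G_F$ put $k(F,H)=\sum_{j>0}i_H(j\chi_0)/j$. The \textit{obstruction} is the formal 1-form
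\begin{equation}
o(G)=\sum_{{\rm corank}\,F=1}\frac{|W_{G_F}|}{|W|}\sum_{H}k(F,H)\,(G_F/H)\,dH ,
\end{equation}
where $G_F/H$ is the product of the other simple factors. Equivalently, $o(G)$ is half the sum of the inner expression over the nodes of the Dynkin diagram. The map $o$ is a derivation of $\PP$. In Cartan's notation,
$$
\begin{array}{ll}
o(A_1)=0,& o(A_3)=dA_2+2A_1dA_1,\\[2pt]
o(A_2)=dA_1,& o(B_3)=dB_2+\frac34dA_2+\frac{11}2A_1dA_1,\\[2pt]
o(B_2)=\frac52dA_1,& o(C_3)=\frac12dB_2+\frac52dA_2+3A_1dA_1,\\[2pt]
o(G_2)=\frac{17}3dA_1.&
\end{array}
$$
So $2B_2-5A_2$, $3G_2-17A_2$ and the combination (\ref{rank3}) have zero obstruction.

For $F\subset F'$ let $P_F^{F'}$ be the polynomial $P_F$ formed in the group $G_{F'}$. It involves only the weights \textit{internal} to $F'$, those which are trivial on $S_{F'}$.

\begin{lemma}\label{poly}
{\rm(a)} Let $F'$ be spanned by $F$ and $\chi$, and let $\chi$ be $j$ times a primitive weight. Then $\partial P_F/\partial m_\chi=P_{F'}(m')/j$, where $m'_{\chi'}$ is the sum of the coordinates of $m$ at the weights restricting to $\chi'$.

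{\rm(b)} The derivative of $P_F$ in the direction $i(t)$ is
\begin{equation}\label{shift}
\sum_{F''}\sum_{H''}k(F'',H'')\,t_{H''}\,P_F^{F''}.
\end{equation}
Here $F''\supset F$ has corank one, $H''$ is a simple factor of $G_{F''}$, and $t_{H''}$ is the sum of the $t_H$, $H\subset H''$, weighted by the index of $H$ in $H''$.
\end{lemma}

\proof For (a), a basis containing $\chi$ has determinant $j$ times that of the restrictions of its other members to $S_{F'}$.

For (b), differentiate the factor $m_\chi$ in the term of $B$. The rest of $B$, together with $F$, spans a flat $F''$ of corank one. Moreover $|\det B|$ is the determinant of $B\setminus\{\chi\}$ in $G_{F''}$ times the absolute value of the weight of $\chi$ on $S_{F''}$. Now sum over the $\chi$ not internal to $F''$, using the behaviour of the Dynkin index under restriction.\qed

Part (b) is the source of all cancellation below. Suppose that shifts are made in the counts for all the groups, by amounts determined within the Levi subgroups. Integrating (\ref{shift}), the change in the count for $G$ has the form
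\begin{equation}\label{defect}
\sum_{F''}\frac{|W_{G_{F''}}|}{|W|}\sum_{H''}k(F'',H'')\,\Xi(G_{F''},H'').
\end{equation}
The number $\Xi(G_{F''},H'')$ is computed entirely in $G_{F''}$. If the data are invariant under automorphisms, it depends only on the isomorphism type of the pair. We call an expression (\ref{defect}) a \textit{defect}. \textit{If $o(\sum k_GG)=0$, then the defects, weighted by $k_G$, sum to zero.}

\subsection{The Main Theorem}

Let $\II_g$ be the Torelli group and $I$ the augmentation ideal of $\Q\II_g$. An invariant of homology spheres gives a function on $\II_g$, by regluing the standard genus $g$ splitting of $S^3$. By \cite{GL,GGP} the invariant is of finite type if and only if, for some $N$ independent of $g$, these functions all vanish on $I^N$.

\begin{theorem}\label{main}
If $\cc\in\PP$ and $o(\cc)=0$, then $\lambda_\cc$ is a rational valued invariant of finite type. Its order is bounded in terms of the ranks of the groups occurring in $\cc$.
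\end{theorem}

\begin{theorem}\label{negative}
If $G$ is simple of rank at least two, then $\lambda_G$ is not of finite type. In fact its values on the Brieskorn spheres $\Sigma(2,3,6n-1)$ are rational numbers with unbounded denominators.
\end{theorem}

\begin{theorem}\label{kernel}
The kernel of $o$ is a polynomial algebra on generators of ranks $1,2,2,3,4,4,6$.
\end{theorem}

\section{Proof of Theorem~\ref{main}}\label{proof-main}

We construct a chain complex which depends on $Y_0$ only through $\ker(H_1\Sigma\to H_1Y_0)$ and certain Maslov classes. The Lagrangians $L_0$ define a cycle in it, and the $L_1$ define a functional on its homology.

\subsection{Frames and gradings}\label{frames}

A \textit{frame} at a point of $Z_F$ is a choice of a maximal isotropic subspace in each block, written $A_\chi$ and $A_H$. The $A_H$ will serve to normalize Maslov indices; tangential spectral flow is used for a like purpose in \cite{CLM2}. Let $\Fr_F$ be the bundle of frames over $(M_{G_F}\cdot\Gamma_F)/\Gamma$. Its fibre is a product of unitary groups, whose $H^1$ has the basis $\iota_\chi,\iota_H$ given by determinants. The tangent spaces of $L_0$ lift $(L_0\cap Z_F)/\Gamma$ to $\Fr_F$. The lift of $\theta$ is our base point.

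There is a unique class $\nu_\chi\in H^1(\Fr_F)$ which vanishes on $L_0$ and restricts on the fibre to
\begin{equation}\label{nu}
\iota_\chi-\sum_H\frac{i_H(\chi)}{i_H(\mathfrak h\otimes\C)}\,\iota_H .
\end{equation}
Indeed, the base is finitely covered by the product of $M_{G_F}$ and a torus. The transgression of (\ref{nu}) has no $\omega_H$ component, by Lemma~\ref{index}. It has no torus component, because the bundle has a section over $L_0$. This gives existence. Uniqueness holds because $H^1$ of the base maps isomorphically to $H^1$ of $(L_0\cap Z_F)/\Gamma$.

The class $\nu_\chi$ defines a principal covering of $\Fr_F$ with group $\Q$, trivialized over the base point. A \textit{grading} of a frame is a point above it in each of these coverings. The $\chi$-grading involves only $A_\chi$ and the $A_H$. The frames of $L_0$, and of its perturbations, are canonically graded.

If $F\subset F'$, an $F$-frame gives an $F'$-frame by direct sums; on the central summands we use the tangent space of $\Gamma_F$. By uniqueness, $\nu_{\chi'}$ pulls back to a rational combination of the $\nu_\chi$. The same linear combination turns $F$-gradings into $F'$-gradings.

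\subsection{The complex}\label{complex}

Perform real blow-ups of $M$ along the $Z_F$, in order of increasing $F$. Take the points of type $F$ in $X\cap(M_{G_F}\cdot\Gamma_F)$. Form their closure in the proper transform of $Z_F$, and divide by $T\times\Gamma$. By the local normal form of a moment map \cite{SL} the result is an orbifold with corners $B_F$, with a face for each smaller flat. Let $E_F\to B_F$ be the bundle of graded frames, pulled back by the blow-down map.

Let $F\subsetneq F'$ and let $A$ be a frame over a point of $B_F$. Take the unit sphere in the sum of those $A_\chi$ with $\chi$ internal to $F'$. Blow it up along its reducible strata and divide by $S_F$. Since $A$ is an invariant Lagrangian, this space maps to the $F$-face of $B_{F'}$, and it carries the graded $F'$-frame determined by $A$. We obtain a bundle over $E_F$, with compact oriented fibre, mapping to $E_{F'}$. Pulling a chain back to this bundle and pushing it forward defines an operator $\lk_{FF'}$.

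Our chains are rational piecewise smooth chains, identified when they define the same current. Put $d_F=g\dim C_F-{\rm rank}\,G_F$. A \textit{$G$-chain of degree $k$} is a family $c=(c_F)$, where $c_F$ is a $(d_F+k)$-chain in $E_F$. Its boundary is
\begin{equation}
(Dc)_{F'}=\partial c_{F'}-\sum_{F\subsetneq F'}\lk_{FF'}(c_F).
\end{equation}
The faces of a blown-up sphere are the composites $\lk_{F''F'}\lk_{FF''}$, so $D^2=0$. The blown-up strata of $L_0$, with their tangent frames, form a cycle $[L_0]$ of degree zero. A perturbation gives a homologous cycle.

Next we tie the groups together. For $F\subset F'$ let $E_F^{F'}$ be obtained from $E_F$ by forgetting the graded subspaces $A_\chi$ with $\chi$ not internal to $F'$. Let $\pi$ denote the projections. Dividing by $\Gamma_{F'}$ gives a bundle
$$\rho\colon E_F^{F'}\to E_F(G_{F'})$$
whose fibre is the torus $S_{F'}^g$. Let $\CC$ consist of the families of $G$-chains $c(G)$, $G\in{\cal S}$, which are invariant under automorphisms and satisfy
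\begin{equation}\label{compatible}
\pi_*c_F(G)=\rho^*c_F(G_{F'})\qquad\mbox{for all }F\subset F'.
\end{equation}
For $F\subset F_1\subset F'$, the bundle defining $\lk_{FF_1}$ is pulled back from $E_F(G_{F'})$. Hence $\CC$ is a subcomplex. By (\ref{levi}) it contains $[L_0]$.

Fix $G$ and $F$. Let $\NN(F')$ be the complex of chains in $E_F^{F'}$ whose projections to $E_F^{F''}$ vanish for all $F\subset F''\subsetneq F'$. Write $\NN_{G,F}$ for the case where $F'$ is the whole root system.

\begin{lemma}\label{filtration}
{\rm(a)} The chain complex of $E_F^{F'}$ has a finite filtration with quotients $\NN(F'')$, $F\subset F''\subset F'$.

{\rm(b)} $\CC$ has a finite filtration whose quotients are the automorphism invariant parts of sums of the complexes $\NN_{G,F}$.

The numbers of steps do not depend on $g$.
\end{lemma}

\proof Suppose chains $c^{F''}$ in $E_F^{F''}$ are given, for $F''$ in a downward closed set of flats containing $F$, and are consistent under projection. We claim they are the projections of one chain.

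The space $E_F$ is a fibre product over $E_F^F$ of bundles, one for each $\chi$. Choose a triangulation of $E_F^F$ transverse to the given chains, and a section of each of these bundles over each simplex. Lift every $c^{F''}$ by using the sections for the missing weights. By M\"obius inversion choose integers $n_{F''}$ with $\sum_{F''\supset F_1}n_{F''}=1$ for all $F_1$ in the set.

The lift of $c^{F''}$ projects in $E_F^{F_1}$ to the lift of $c^{F''\cap F_1}$. So $\sum n_{F''}\,{\rm lift}(c^{F''})$ projects to $c^{F_1}$, which proves the claim.

For (a), filter by the vanishing of the projections to successively larger flats; the claim identifies the quotients. For (b), order the pairs $(G,F)$ by the rank of $G$ and then by that of $F$, and filter by the vanishing of the earlier components. By the claim, and by averaging over automorphisms, a solution of (\ref{compatible}) for the earlier pairs extends to the later ones.\qed

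\subsection{The count}\label{count}

The blown-up $L_1(G_F)/T$ is a neat suborbifold of $B_F$ of codimension $d_F$. We denote it, and its preimage in $E_F$, by $L_1$. Over it the $\chi$-\textit{wall} is the set where $A_\chi$ is not transverse to $TL_1$.

Let $e\in E_F$ lie over $L_1$ and off the walls. Join the base point to its frame by a path in $\Fr_F$ lying over $L_1(G_F)$. Let $n_\chi$ be the Maslov index of $(A_\chi,TL_1)$ along the path. Let $w_H\in\R$ be the total winding of the determinant of $A_H$ relative to $TL_1$, for a fixed invariant splitting of $N_H$. Transport the base grading along the path, and let $\delta_\chi\in\Q$ be the amount by which the grading of $e$ exceeds it. Put
\begin{equation}\label{winding}
m_\chi(e)=n_\chi-\sum_H\frac{i_H(\chi)}{i_H(\mathfrak h\otimes\C)}\,w_H+\delta_\chi .
\end{equation}
As $L_1(G_F)$ is simply connected, (\ref{nu}) shows that this is independent of the path. Three properties follow from the formula.
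\begin{enumerate}
\item[(i)] On crossing the $\chi$-wall at a generic point, $m_\chi$ jumps by $\pm1$.
\item[(ii)] Off the walls $m$ varies only by shifts, of an amount determined in $E_F(G_F)$.
\item[(iii)] At a point of $\lk_{FF'}(e)$ over $L_1$, the vector $m$ for $F'$ is the vector $m'$ of Lemma~\ref{poly}(a) plus a shift. The amount is determined in $E_F(G_{F'})$.
\end{enumerate}
To see (iii), use the same path for $F$ and $F'$. Then the $n_\chi$ add. The other terms differ by multiples of the $i_{H'}(\chi')$, with coefficients involving only the windings and the internal gradings.

A $G$-chain of degree at most one is in \textit{general position} if its simplices and their faces are transverse to $L_1$ and to all strata of the union of the walls. In degree zero it then meets $L_1$ in finitely many points off the walls. In degree one it meets $L_1$ in arcs, which cross one wall at a time, where $A_\chi\cap TL_1$ is a complex line. For $c$ of degree zero put
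\begin{equation}
\Lambda_G(c)=\frac1{|W|}\sum_F\ \sum_{e\in c_F\cap L_1}{\rm mult}(e)\,P_F(m(e)),
\end{equation}
where ${\rm mult}$ is the orbifold intersection multiplicity. For $\cc=\sum k_GG$ write $\Lambda_\cc=\sum k_G\Lambda_G$.

\begin{lemma}\label{stokes}
If $b\in\CC$ has degree one and is in general position, then $\Lambda_G(Db)$ is a defect.
\end{lemma}

\proof The contribution of $\partial b_F$ is the net change of $P_F(m)$ along the arcs $b_F\cap L_1$. This consists of jumps and a continuous part. Since $P_F$ is affine in each variable, Lemma~\ref{poly}(a) shows that the jump at a $\chi$-crossing is $\pm P_{F'}(m')/j$.

A point of $\lk_{FF'}(b_F)\cap L_1$ is a line of vectors of type $F'$ in $A\cap TL_1$. By general position it lies in a single $N_\chi$. So these points correspond one to one with the crossings, and $F'$ is spanned by $F$ and $\chi$. The intersection there is transverse, with isotropy of order $j$. Its multiplicity is $\pm1/j$, with the same sign as the jump (Lemma~\ref{sign}).

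Thus the jumps cancel the contributions of the $\lk_{FF'}(b_F)$, up to the shifts in (iii). What remains is due to those shifts and to the shifts in (ii). Expand both by (\ref{shift}). The term belonging to $F''$ is the integral over $b_F\cap L_1$, or the sum over its crossings, of an expression pulled back from $E_F(G_{F''})$.

By (\ref{levi}), $L_1$ is a section of $\rho$ over $L_1(G_{F''})$. By (\ref{compatible}), the term therefore equals the same integral or sum over $b_F(G_{F''})\cap L_1$. Summing over $F\subset F''$ gives (\ref{defect}).\qed

\begin{prop}\label{functional}
If $o(\cc)=0$, then $\Lambda_\cc$ defines a linear functional on $H_0(\CC)$. Its value on $[L_0]$ is $\lambda_\cc(Y)$, and is rational.
\end{prop}

\proof We first show that if $c$ has degree 0 or 1 and $Dc$ is in general position, then $c$ can be put in general position by adding a boundary.

Chains in general position compute the homology of each $E_F^{F'}$. The proof of Lemma~\ref{filtration} applies to them, if the triangulation and sections are generic. By the five lemma they also compute the homology of $\NN_{G,F}$.

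Now proceed along the filtration of $\CC$, and suppose the components before $c_F(G)$ have been treated. The projections of $c_F(G)$ are then in general position. So is its boundary, by the description of the links in the last proof. Subtract a chain in general position with the same projections. The difference lies in $\NN_{G,F}$, where it can be moved into general position relative to its boundary. Extend the homology which does this to $\CC$, by Lemma~\ref{filtration}.

Lemma~\ref{stokes} and the cancellation of defects now give the first statement. For a non-degenerate perturbation, the vectors (\ref{area}) and (\ref{winding}) both differ from $n$ by shifts determined in $G_F$. So $\Lambda_\cc([L_0'])-\lambda_\cc(Y)$ is a sum of defects, and is zero. In the same way $m$ may be replaced by $n$, averaged over automorphisms, and this gives a rational number.\qed

\proofof{Proposition~\ref{invariance}} Two small perturbations give a $G$-chain of degree one near $L_0$. Move it slightly into general position, one flat at a time. Its intersection with $L_1$ lies near the tangent frames of $L_0$ along $L_0\cap L_1$. Hence formula (\ref{area}) defines $m$ on it.

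This $m$ satisfies (i), and satisfies (ii) and (iii) with no shifts, because the areas are locally constant and additive. The first two paragraphs of the proof of Lemma~\ref{stokes} show that (\ref{lambda}) does not change.

If the splitting is stabilized, multiply $L_0'$ and $L_1$ by the two coordinate copies of $G$ in $G^2$. These meet only at $\theta$, where the derivative of the commutator vanishes. So the intersection is unchanged, and the tangent spaces acquire a constant transverse pair of summands. The signs and the vectors $m$ are therefore unchanged. The Reidemeister-Singer theorem gives invariance. For $G\times G'$ use product perturbations.\qed

\subsection{The action of the Johnson kernel}

Let $\KK\subset\II$ be the Johnson kernel and the Torelli group of $\Sigma$, relative to the disk. By Johnson \cite{Jo}, every homomorphism from $\II$ to a rational vector space vanishes on $\KK$.

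The group $\II$ acts on $B_F$ and on $\Fr_F$, fixing the base point. For $\phi\in\II$ the class $\phi^*\nu_\chi-\nu_\chi$ comes from $H^1$ of the base, on which $\II$ acts trivially. It is therefore a homomorphism in $\phi$, and vanishes on $\KK$. So $\KK$ acts on the $E_F$, by the lifts which are trivial over the base point. It then acts on $\CC$, preserving the filtrations, and $\phi[L_0]=[\phi L_0]$.

Define the \textit{length} of a $\KK$-module to be the least power of the augmentation ideal of $\Q\KK$ which annihilates it. Length is subadditive in exact sequences. Below, \textit{bounded} means bounded in terms of ${\cal S}$ alone.

\begin{prop}\label{sqrt}
$H_0(\CC)$ has length at most $C\sqrt g$, with $C$ bounded.
\end{prop}

\proof \textit{Step 1: $H_*(B_F)$ has bounded length.} Consider the Leray spectral sequence for the compactly supported equivariant cohomology $H^*_{T,c}(X)$, with respect to the proper map $X/T\to U/T$ induced by $\mu$. It has at most $\dim G+1$ columns. The stalks of its sheaves are the groups $H^*_{T_\eta}(\mu^{-1}(\eta))$.

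By (c), $\KK$ acts trivially on the equivariant cohomology of $\mu^{-1}(\eta)$ for $G_\eta$, and so for a maximal torus of $G_\eta$. Passing to a subtorus takes at most ${\rm rank}\,G$ Gysin sequences. Hence the stalks, and $H^*_{T,c}(X)$, have bounded length.

The points of type $F$ in $X$ are finitely covered by the product of a torus and the regular part of $X_{G_F}$. The group $\KK$ acts trivially on the torus. By induction on the rank, and the exact sequences of the stratification, $H^*_c(X^{\rm reg}/T)$ has bounded length. The interior of $B_F$ is a finite quotient of the product of $X_{G_F}^{\rm reg}/T$ and a torus. Poincar\'e duality completes this step.

\textit{Step 2: frames.} A bundle of ungraded frames over $B_F$ is a bundle of unitary isomorphisms $N_+\to N_-$. So it is pulled back from the diagonal of a product of spaces $BU(n)\times BU(n)$. The splittings of a block form a contractible space, so $\KK$ acts on the associated Eilenberg-Moore spectral sequence.

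The $E_2$ term is the Koszul homology of $H^*(B_F)\otimes\Lambda$. Here $\Lambda$ is an exterior algebra with at most $b$ generators in each odd degree, $b$ being the number of blocks. The action is through $H^*(B_F)$. The Chern classes are invariant, so the filtration of $H^*(B_F)$ by powers of the augmentation ideal is compatible with the Koszul differential. Thus $E_2$ has bounded length.

A monomial with $j$ factors in $\Lambda$ has degree at least $j^2/b$. In total degree $p$ the spectral sequence therefore has at most $\sqrt{bp}+1$ columns. So the $p$-th homology of the frame bundle has length $O(\sqrt p+1)$.

\textit{Step 3: gradings.} The monodromy of the grading covers is generated by loops in the fibre. Split $E_F^{F'}$ according to the cosets of the monodromy group; each piece is preserved by $\KK$.

Rotating the $A_\chi$ gives an action of some $\R^k$ on a piece. The quotient of the piece by a lattice of full rotations is the product of a $k$-torus and a deformation retract of the piece. This quotient is also a finite cover of the ungraded frame bundle, connected on each fibre, and so has the same rational homology. Hence the homology of the piece injects into that of the ungraded bundle, and Step 2 applies to $E_F^{F'}$.

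\textit{Step 4.} By Lemma~\ref{filtration}, $H_0(\CC)$ is obtained by a bounded number of exact sequences from groups $H_p(E_F^{F'})$ with $p=O(g)$.\qed

\subsection{Completion of the argument}

Let $o(\cc)=0$, and let $f_g$ be the function on $\II_g$ defined by $\lambda_\cc$. Write $R=\Q\II_g$. Let $J\subset R$ be the kernel of the map to the commutative ring $\Q[\II_g/\KK_g]$. Apply Propositions~\ref{functional} and~\ref{sqrt} to all the splittings $(Y_0,\phi^{-1}Y_1)$ with $\phi$ in the Torelli group. We obtain
\begin{equation}\label{J}
f_g(J^n)=0\qquad\mbox{for }n\ge C\sqrt g .
\end{equation}

\begin{lemma}\label{algebra}
There is a bounded $C'$ such that $f_g(I^n)=0$ for $g\ge6$ and $n\ge C'\sqrt g$.
\end{lemma}

\proof We need two known facts. First, for $g\ge6$ the module $H_1(\KK_g)$ is unipotent under $\II_g$, with three irreducible symplectic constituents \cite{DHP,MSS}. So $I^3$ annihilates it. Second, $\II_g/\KK_g$ is generated by the Torelli elements which extend over one or the other handlebody \cite{Mo}.

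Put $\ad_\phi(y)=\phi y\phi^{-1}-y$, and let $J_i$ be spanned by the results of applying $i$ such operators to elements of $J$. We have $J/J^2\cong\Q[\II_g/\KK_g]\otimes H_1(\KK_g)$, with conjugation acting on the second factor. So $J_3\subset J^2$. Since
$$\ad(yz)=\ad(y)z+y\,\ad(z)+\ad(y)\ad(z),$$
induction on $i$ gives $J_i\subset J^{\lceil(i+3)/5\rceil}$.

Give the elements of $J_i$ \textit{level} $i+1$. Consider words whose factors are $p$ elements of $I$, elements of various $J_i$ of total level at least $\ell$, and arbitrary elements of $\II_g$. Such a word lies in $J^{\lceil\ell/5\rceil}$.

By the second fact, an element of $I$ is a sum of terms of the forms $(a-1)r$, $r(b-1)$ and $y\in J$. Here $a$ extends over $Y_1$ and $b$ over $Y_0$, so $f_g$ vanishes on $(a-1)R$ and on $R(b-1)$. Substitute this for one factor from $I$, and move $a-1$ to the left end of the word and $b-1$ to the right end.

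Each commutator produced raises the level by at least one, and uses at most two factors from $I$. Hence the value of $f_g$ on a word of type $(p,\ell)$ is a combination of its values on words of type $(p-2,\ell+1)$. Starting from $(2\ell,0)$ with $\ell\ge5C\sqrt g$, we conclude by (\ref{J}).\qed

We now remove the dependence on $g$. Regard the surface with one boundary component as a disk with $g$ standard handles. As in Church-Putman \cite{CP}, each set $V$ of handles has a subsurface $\Sigma_V$, and these are nested up to isotopy. The boundary of $\Sigma_V$ bounds a disk in both handlebodies.

By Johnson \cite{Jo}, $H_1(\II)=\Lambda^3H_1(\Sigma)$. This is spanned by the classes of elements supported in the $\Sigma_V$ with $|V|=3$. So $I^k/I^{k+1}$ is spanned by products
$$(\phi_1-1)\cdots(\phi_k-1)$$
of such elements. All the factors of one product are supported in a single $\Sigma_V$ with $|V|\le3k$. The other handles are trivial stabilizations, so the value of $f_g$ on the product is a value of $f_{3k}$ on $I^k$.

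By Lemma~\ref{algebra} this vanishes once $k\ge2$ and $k\ge C'\sqrt{3k}$, that is for all $k\ge N$, with $N$ bounded. Thus $f_g(I^k)=f_g(I^{k+1})$ for $k\ge N$. By Lemma~\ref{algebra} again, these images are zero for large $k$. Hence $f_g(I^N)=0$ for all $g\ge6$, and by stabilization for all $g$. This proves Theorem~\ref{main}.\qed

\section{Proofs of Theorems~\ref{negative} and~\ref{kernel}}\label{others}

\proofof{Theorem~\ref{negative}} Let $G$ have rank $r\ge2$, put $p=6n-1$, and let $Y=\Sigma(2,3,p)$. The area $\int_{\widehat D}\omega_H$ in (\ref{area}) is, up to sign and modulo integers, the Chern-Simons invariant of the nearby flat $H$-connection \cite{RSW}.

These invariants lie in $\frac1{dp}{\bf Z}$, with $d$ depending only on $G$. To see this, split a faithful representation of $H$ into irreducible representations of $\pi_1Y$. On each, the Seifert fibre acts by a scalar. So its adjoint bundle extends flatly over the orbifold mapping cylinder of the Seifert fibration, whose isotropy groups have orders $2$, $3$ and $p$ (compare \cite{FS}). The other denominators in (\ref{lambda}) are bounded in terms of $G$. In particular $\lambda_G(Y)$ is rational.

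Now let $p$ be a large prime. A flat of corank $s$ contributes a pole at $p$ of order at most $s$. The empty flat contributes only $\theta$, where $m=0$. So the pole of order $r-1$ comes entirely from the flats $F=\{\pm\beta\}$, for which $G_F=SU(2)$.

Its coefficient at such a flat involves the number $P_F(i(1))$. This is positive, because the roots not orthogonal to $\beta$ span an irreducible root system.

By Fintushel-Stern \cite{FS}, $Y$ has $2n$ classes of irreducible $SU(2)$ representations. They are non-degenerate and all have the same sign. Their Chern-Simons invariants are $(6k+1)^2/24p$, $0\le k<2n$, up to a common sign. Each class gives $\chi(S^2)=2$ torus orbits, counted with sign. Hence for a non-zero rational $\kappa$ independent of $p$,
$$p^{r-1}\lambda_G(Y)\equiv\pm\kappa\sum_{k=0}^{2n-1}(6k+1)^{2r-2}\pmod p .$$
In terms of Bernoulli polynomials the sum is
$$\frac{6^{2r-2}}{2r-1}\Bigl(B_{2r-1}(2n+\tfrac16)-B_{2r-1}(\tfrac16)\Bigr).$$
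Modulo $p$ we have $2n+\frac16\equiv\frac12$, and $B_{2r-1}(\frac12)=0$. On the other hand $B_{2r-1}$ has no zero in $(0,\frac12)$. So $p^{r-1}$ divides the denominator of $\lambda_G(Y)$ for all large primes $p\equiv-1\bmod6$.

The manifolds $\Sigma(2,3,6n-1)$ are the $1/n$ surgeries on a trefoil, up to orientation. They are thus obtained by the powers of one separating twist. A finite type invariant is a polynomial in $n$ on such a family. If its values are rational, their denominators are bounded.\qed

\proofof{Theorem~\ref{kernel}} Write $o(\cc)=\sum_H\partial_H(\cc)\,dH$. Each $\partial_H$ is a derivation of $\PP$ lowering rank by ${\rm rank}\,H+1$. It is zero for $H=G_2,F_4,E_8$, which are not Levi factors of any larger simple group.

For the other $H$, the constant terms of the $\partial_H$ are linearly independent. Indeed, adding a node at the end of the diagram assigns to $H$ the next group in its series. The resulting matrices of constant terms are triangular, with type $A$ first and type $E$ last, and have positive diagonal.

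The $\partial_H$ are in involution. To see this let $F$ have corank two, and let $H_1,H_2$ be distinct simple factors of $G_F$. Apply (\ref{shift}) twice to the derivative of $P_F$ in the directions $t_{H_1}$ and $t_{H_2}$, and sum over $F$ with the weights $|W_{G_F}|/|W|$.

The flats $F''$ in which $H_1$ is still a simple factor give $\partial_{H_2}\partial_{H_1}G$. The other $F''$ contribute only if $H_1$ and $H_2$ lie in one factor $H''$. They then give a multiple of $\partial_{H''}G$, with a coefficient in $\PP$ independent of $G$. The derivative is symmetric in $H_1$ and $H_2$. So $[\partial_{H_1},\partial_{H_2}]$ is a $\PP$-linear combination of the $\partial_{H''}$.

Apply the formal Frobenius theorem to the subalgebra generated by the groups of rank at most $r$. By homogeneity the first integrals can be chosen to be homogeneous polynomials. So $\ker o$ is a polynomial algebra. Its number of generators of rank $r$ is the number of simple groups of rank $r$, less the number of non-zero $\partial_H$ with ${\rm rank}\,H=r-1$:
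$$
\begin{array}{l|ccccccccc}
r&1&2&3&4&5&6&7&8&\ge9\\ \hline
\mbox{simple groups}&1&3&3&5&4&5&5&5&4\\
\mbox{non-zero }\partial_H&0&1&2&3&4&4&5&5&4
\end{array}
$$
This gives the stated ranks.\qed

\section{Orientation}\label{orient}

\subsection{Conventions}

Identify a neighbourhood of $L_1$ with its cotangent bundle. Call a motion of the graph of $dq$ \textit{positive} if the Hessian of $q$ increases. Maslov indices and windings are counted in this direction.

The subspaces $A_\chi$ are complex, so the fibres defining $\lk_{FF'}$ are coherently orientable. Orient the strata of $L_0$. Then orient these fibres, and those of $\rho$, so that $[L_0]$ is a cycle satisfying (\ref{compatible}). Let automorphisms act on chains with the signs for which $[L_0]$ is invariant.

At a clean intersection orbit of type $F$, the tangent space of $M$ is the sum of four parts:
\begin{itemize}
\item the tangent space of the reduced space of $G_F$;
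\item the orbit directions and their duals;
\item the central directions;
\item the blocks $N_\chi$.
\end{itemize}
After a positive rotation the last three contribute constant signs to $\epsilon(x)$. For the $N_\chi$ this is because the subspaces are complex. So $L_1\subset B_F$ can be co-oriented in such a way that the intersection sign is always $\epsilon(x)$.

The signs in the central and normal directions are the same at $x$ as at $\theta$. Hence $\epsilon(x)$ is the same in $G$ as in $G_F$. It follows that intersection numbers are compatible with $\rho^*$ and with automorphisms.

\subsection{Crossings}

\begin{lemma}\label{sign}
At a crossing of the $\chi$-wall by an oriented arc of $b_F\cap L_1$, the multiplicity of $\lk_{FF'}(b_F)\cap L_1$ is $1/j$ times the jump of $m_\chi$.
\end{lemma}

\proof The ratio of the two signs is constant on the space of simple crossings, which is connected. So one example suffices.

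Near an orbit of type $F$ in $L_1$ take the graphs of $dq_s$. Here $q_s=s|v|^2+|v|^4$ on a complex line of weight $\chi$, and $q_s$ is a fixed non-degenerate quadratic form in the remaining directions of a slice. As $s$ increases through $0$, $m_\chi$ increases by one.

For $s<0$ there is one further orbit, at $|v|^2=-s/2$. It has type $F'$, and its stabilizer has $j$ times as many components. Its Hessian is positive in the radial direction, so it has the same sign $\epsilon$ as the central orbit. This orbit disappears at $s=0$.

Let $b$ be the trace of the family. The two ends of $b_{F'}$ then contribute $-\epsilon/j$ to $\partial b_{F'}\cap L_1$, relative to the weight of the central orbit. The total multiplicity of $\partial b_{F'}\cap L_1$ is zero, and the rest of $\partial b_{F'}$ meeting $L_1$ is $\lk_{FF'}(b_F)$. So the link contributes $+\epsilon/j$, as required.\qed

\end{document}
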